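# Coordinated Motion Planning with Many Robots: Polylogarithmic Approximation and Its Limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coordinated motion planning asks for a collision-free schedule that takes $k$ robots to their destinations in an $n$-vertex graph with minimum total travel length. Recent exact algorithms, for grids and for discretized simple polygons, treat $k$ as a small parameter. We study what can be achieved in polynomial time when $k$ is unrestricted.

We give a polynomial-time algorithm with polylogarithmic approximation ratio on all graphs, for instances whose $2k$ terminals are distinct. Without a condition of this kind, no such algorithm exists unless P = NP: the problem is NP-hard to approximate within $2^{\log^{1-\varepsilon}n}$, even on subcubic graphs. The same bound holds for classical pebble motion with one empty vertex, the generalization of the 15-puzzle to graphs. Finally, under a standard assumption, a power of $\log n$ is unavoidable even with distinct terminals.

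## 1 Introduction

In Coordinated Motion Planning (CMP), also called Multi-Agent Pathfinding, each of $k$ robots must travel from a starting vertex to a destination vertex of a graph $G$ without colliding with the others. We consider the objective of minimizing the total distance traveled. The sequential version of the problem is the pebble motion problem of Kornhauser, Miller and Spirakis [15]. Finding an optimal schedule is NP-hard, even on grids [12, 13, 19].

A recent line of work copes with this hardness by using $k$ as a parameter. CMP is fixed-parameter tractable on full grids [10], on graphs of bounded treewidth [7], and, by a result of Deligkas, Eiben, Ganian and Kanj [6], on discretized simple polygons. The warehouse systems that motivate these papers, however, run thousands of robots. For them the basic question is how close to the optimum one can get in time polynomial in both $n$ and $k$. To our knowledge, neither a subpolynomial ratio on general graphs nor a superconstant lower bound was known.

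**Contributions.** We show that the answer depends on how far the robots are from free space. Let OPT be the optimal length. Let vac be the least total distance needed to move all robots to distinct, initially empty vertices, ignoring collisions. If the $2k$ terminals are distinct, then the destinations are such vertices, so $\mathrm{vac}\le\mathrm{OPT}$.

**Theorem 1.** *There is a polynomial-time algorithm that, given a solvable instance of CMP on any graph, computes a schedule of length $O(\log^8 n\log\log n)\cdot(\mathrm{OPT}+\mathrm{vac})$. In particular, it is a polylogarithmic approximation for instances with distinct terminals. On discretized simple polygons, the factor improves to $O(\log^4n\log\log n)$.*

The term vac cannot be dropped.

**Theorem 2.** *For every $\varepsilon>0$, it is NP-hard to approximate CMP within $2^{\log^{1-\varepsilon}n}$, even on subcubic graphs with exactly one empty vertex. This also holds if robots must move one at a time.*

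The ratio in Theorem 1 is also optimal up to the exponent of the logarithm.

**Theorem 3.** *For every $\varepsilon>0$, CMP with distinct terminals has no polynomial-time $O(\log^{1/2-\varepsilon}n)$-approximation unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$.*

The direct approach to Theorem 1 would send the robots along shortest paths and resolve conflicts one at a time. It fails because of long paths of degree-2 vertices. Passing a group of robots parked deep inside such a path is expensive, so the algorithm must decide which groups to disturb. It must also let many robots pass each time it does so. Our proof has four ingredients:

1. a reduction to permuting robots that occupy every part of $G$ at density about one half or less;
2. operations that sort the robots of a degree-2 path at an adjacent vertex of higher degree;
3. a network design problem that selects the paths to be opened; and
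4. a routing procedure that sends robots through these paths in batches.

**Further Related Work.** Constant ratios are known for the $(n^2-1)$-puzzle [19], for token swapping [16], for the makespan on full grids [8], and for weakly monotone motions of discs that have room to revolve [21]. Papadimitriou et al. [18] gave an $O(\sqrt n)$-approximation for a single robot among movable obstacles. An additive error of $O(k^5)$ can be achieved in FPT time [7]. Geft [11] studies hardness on trees. For worst-case bounds on the length of a schedule, see [15, 17, 20].

We borrow several ideas. Undoing a preparatory schedule after a local exchange goes back at least to [15]. A bound of the form $O(w^2\log w)$ for sorting on trees, as in Lemma 10, is due to Nakamigawa and Sakuma [17]; we prove the version we need. Our amortization follows Hennie and Stearns [14], and our buffers are filled as in lazy funnelsort [3]. Charikar and Raghavachari [4] used tree embeddings to batch trips in vehicle routing.

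## 2 Preliminaries

A *junction* is a vertex of degree at least 3. A *corridor* is a component of $G$ minus its junctions. If $G$ is connected and has a junction, then a corridor is a path $p_1,\dots,p_L$. Its *ends* are the junctions adjacent to $p_1$ (left) and to $p_L$ (right). The ends may coincide, and there is no right end if $p_L$ is a leaf.

A corridor is *cyclic* if it lies on a cycle, and *separating* otherwise. The *sides* of a separating corridor $K$ are the components of $G-K$. A *discretized simple polygon* consists of the grid vertices and grid edges contained in a simple polygon [6].

**The Motion Planning Problem.** The starting vertices are pairwise distinct, and so are the destinations. In one time step, any set of robots may move along edges, provided that no two end on the same vertex or use the same edge. The *length* of a schedule is its number of edge traversals. Empty vertices are called *holes*.

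The moves of one step form disjoint paths and cycles. We may therefore view a schedule as a sequence of *slides*, in which one robot moves into a hole, and *rotations* of fully occupied cycles. Some schedule can be found in polynomial time whenever one exists [20], and we consider only solvable instances.

**Observation 4.** *In a connected graph, suppose that the occupied set can be matched to a set $Y$ with total distance $d$. Then at most $d$ slides make $Y$ the occupied set.*

Indeed, take a cheapest matching that fixes the common vertices. For each remaining pair, shift the robots along a shortest path between its two vertices. When we *vacate* some vertices, we use this observation to bring holes to them.

An *operation* is a schedule that restores the set of occupied vertices. It permutes the robots, and its *cost* is its length. Schedules are reversible and do not depend on the names of the robots, which gives the following.

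**Observation 5.** *Suppose that after a schedule of length $\ell$, some robots can be permuted at cost $c$. Then they can be permuted in the same way in the original position, at cost $2\ell+c$. The same bound holds for exchanging disjoint pairs of robots, if the exchanges are possible at various moments of the schedule at total cost $c$.*

For both claims, run the schedule with the extra operations inserted, and then run it backwards without them. We use Observation 5 freely. Note that two robots in a claw $K_{1,3}$ whose other two vertices are empty can be exchanged at cost $O(1)$.

**Network Design.** In Fixed-Charge Design, each edge $e$ of a graph has a length $l_e\ge0$ and a charge $c_e\ge0$, and $q$ vertex pairs are given. The goal is to choose an edge set $E'$ that minimizes its total charge plus the sum of the distances in $E'$ between the pairs. This is non-uniform buy-at-bulk design with unit demands.

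**Theorem 6** ([5]). *Fixed-Charge Design has a polynomial-time $O(\log^4q)$-approximation.*

**Theorem 7** ([1]). *Given a connected graph with $n$ vertices and $m$ edges, one can find in polynomial time a spanning tree $T$ with $\sum_{uv\in E}\mathrm{dist}_T(u,v)=O(m\log n\log\log n)$.*

We apply Theorem 7 to multigraphs with polynomially many edges, by subdividing every edge once.

## 3 Technical Overview

**Step 1: Slots.** We spread the robots onto vertices called slots, each with its own hole nearby. What remains is to realize a permutation $\pi$ of the slots. This is the only step that pays for vac.

**Step 2: Lanes.** Exchanging robots on opposite sides of a junction now costs only their distance. The difficult places are corridors with several slots, called lanes. Permuting the first $j$ robots of a lane costs little more than walking them to its end.

**Step 3: Network design.** In an optimal schedule, each lane either retains a block of robots that nobody passes, or pays for walking all of its robots out. The second cost acts as a fixed charge, so Theorem 6 can choose the lanes to open.

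**Step 4: Batches.** We route along a low-stretch tree. The slots of each opened lane serve as buffers, so that its charge is paid once per batch and not once per robot.

Theorem 2 exploits the absence of holes. A robot can then cross a corridor only if a whole cycle turns, and one turn can serve many robots that are far apart.

## 4 Initial Setup

We treat the components of $G$ separately and assume that vac is finite. If $n<18$, we use brute force. On a path, the robots keep their order and move straight to their destinations. On a cycle, we do the same for the cheapest order-preserving lift of the destinations to the infinite path. Hence we assume that $G$ is connected, has a junction, and has at least 18 vertices.

**Lemma 8.** *In polynomial time we can find a set $U$ of $k$ vertices, called slots, such that:*

* **(N1)** *each slot is joined to its own non-slot partner by a path of length at most 2, and these paths are edge-disjoint;*
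* **(N2)** *if a separating corridor has at least two vertices, then each of its sides contains at least two non-slots.*

*We can also find schedules that move the robots onto $U$ from their starting vertices and from their destinations, of lengths at most $3\,\mathrm{vac}$ and $\mathrm{OPT}+3\,\mathrm{vac}$, respectively.*

*Proof.* Compute an assignment $s_i\mapsto s_i'$ of the starting vertices to holes that attains vac. Root a spanning tree, at a vertex different from all $s_i$ and $s_i'$ if $n$ is odd. Going bottom-up, pair the unpaired children of each vertex with each other, and pair a leftover child with the vertex itself. The pairs are joined by edge-disjoint paths of length at most 2. Only the root can remain unpaired, and only if $n$ is odd.

Each pair contains at most two of the $2k$ vertices $s_i,s_i'$. By Hall's theorem, we can give each robot $i$ its own pair containing $s_i$ or $s_i'$. We choose one vertex from each of these $k$ pairs as a slot. This gives (N1). Since $\mathrm{vac}\ge k$, Observation 4 gives the two schedules.

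Let $Z$ be a side as in (N2). Then $|Z|\ge3$, and at most one pair leaves $Z$. So (N2) holds unless $|Z|=3$ and a pair leaves $Z$. In that case, the outer vertex of the pair lies in the corridor, and we prefer it to the inner vertex when choosing a slot. These preferences do not conflict, because no vertex of a separating corridor with two or more vertices lies in a side of size 3. ∎

It remains to realize a permutation $\pi$ of $U$. The minimum cost $\|\pi\|$ of doing so is at most $2\,\mathrm{OPT}+6\,\mathrm{vac}$.

By (N1), a vertex set with $e$ outgoing edges has at most $e$ more slots than non-slots. In particular, $G$ has at least $\max(k,n/2)$ holes.

**Lemma 9.** *Let $P$ be a subpath of a corridor, let $Z$ be a component of $G-P$, and let $v\in Z$. If $O(t)$ non-slots are occupied, then either $|Z|=O(t)$, or $Z$ has $t$ holes within distance $O(t)$ of $v$ in $Z$.*

*Proof.* Let $g$ non-slots be occupied. If $Z$ is large enough, take a connected set of $2(t+g)+2$ vertices in $Z$ that contains $v$, and replace each slot in it by its partner. At most two partner paths leave $Z$, and the replacement is at most two-to-one. This yields $t+g$ nearby non-slots, of which at least $t$ are holes. ∎

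## 5 Lanes and Local Operations

Let $v$ be an end of a corridor, and let $Z$ be a connected subgraph containing $v$. The *capacity* of $Z$ is its number of holes if $v$ lies on a cycle of $G$, and one less otherwise.

**Lemma 10.** *Let the first $w\ge2$ vertices $p_1,\dots,p_w$ of a corridor with end $v$ be occupied, where $p_w$ is not adjacent to $v$ unless $w=2$. Let $Z$ be the component of $G-\{p_1,\dots,p_w\}$ containing $v$. Suppose that $Z$ has capacity at least $w$. Suppose also that $|Z|\le\delta$, or that $Z$ has $w+1$ holes within distance $\delta$ of $v$. Then any permutation of these $w$ robots can be realized at cost $O(w\delta+w^2\log w)$.*

*Proof.* If $v,p_1,p_2$ form a triangle, we vacate $v$ and slide around it. Otherwise, order $Z$ as $v,z_1,z_2,\dots$ so that $z_1,z_2$ are adjacent to $v$ and every prefix is connected.

*Case 1: $Z$ has at least $w+1$ holes.* Vacate $v,z_1,\dots,z_w$. Call $u$ robots *ready* if they occupy $p_1,\dots,p_u$ and the vertices $v,z_1,\dots,z_u$ are empty. Any consecutive subgroup of $u$ ready robots can be made ready with $O(u^2)$ slides: push its predecessors to $z_u,z_{u-1},\dots$, and advance the subgroup.

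Let $E(u)$ be the cost of exchanging two adjacent blocks, each of at most $u$ robots, that are together ready. A claw gives $E(1)=O(1)$. Halving both blocks gives $E(u)\le4E(\lceil u/2\rceil)+O(u^2)$, so $E(u)=O(u^2\log u)$.

To bring a given subset of $u$ ready robots to the front, do so recursively in both halves and then exchange two blocks. To realize a permutation, bring the robots destined for the first half to the front and recurse on both halves. Both recursions cost $O(u^2\log u)$.

*Case 2: $Z$ has exactly $w$ holes.* Then $|Z|\le\delta$ and $v$ lies on a cycle. The construction of Case 1 permutes the first $w-1$ robots. Every permutation is a product of two such permutations and at most one exchange of the last two robots $A,B$. For this exchange, push the first $w-2$ robots into $Z$, and advance $A,B$ to $p_1,p_2$.

If the corridor is cyclic, then $G-\{p_1,p_2\}$ is connected and contains all the holes of $G$. We vacate $v,z_1,z_2$ and use a claw.

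Otherwise, $Z$ contains a cycle $(v,y,z,\dots,x)$, where possibly $z=x$, and it has two holes. Vacate $v$ and $y$, and slide $A$ to $y$. Move the hole at $v$ once around the cycle so that $A$ advances to $z$. Slide $B$ to $v$ and rotate the cycle one step backwards. Now $A$ is on $y$ and $B$ is on $x$. Slide the robot on $v$ to $p_2$, and use the claw $\{v,p_1,x,y\}$. ∎

From now on, all operations start with the robots on the slots.

**Lemma 11.** *If two slots are joined by a path $Q$ that contains a junction and no other slot, then their robots $A,B$ can be exchanged at cost $O(|Q|)$.*

*Proof.* Slide $A$ and $B$ along $Q$ to adjacent vertices $x$ and $y$, one of which is a junction. Take a connected set of 18 vertices containing $x,y$, and add the partner paths of its slots. The resulting set $Y$ has constant size and at least seven holes.

Suppose that three components of $G[Y]-\{x,y\}$ contain holes. Two of them are adjacent to the same one of $x,y$. Vacating a neighbor in each gives a claw, and we are done.

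Otherwise, some component $W$ has four holes. By symmetry, let $w_1\in W$ be adjacent to $y$. If $w_1$ is not a junction, let $w_2\in W$ be its other neighbor.

If $w_1$ or $w_2$ is a junction, choose two of its neighbors other than its predecessor on $y,w_1,w_2$. Using the holes of $W$, vacate the path to this junction and those chosen neighbors that are not $x$ or $y$. Advancing $B$ and $A$ along the path gives a claw.

In the remaining case, $w_1$ and $w_2$ lie in a corridor with an end $v\in\{x,y\}$. Vacate $w_1,w_2$ within $W$, and advance the two robots to the first two vertices $p_1,p_2$ of this corridor. Let $Z$ be the component of $G-\{p_1,p_2\}$ containing $v$.

If the corridor is cyclic, then $Z$ contains all the holes. Otherwise, $Z$ is a side, and it initially had two holes by (N2). The path $Q$ contains a junction of $Z$, so one of $A,B$ started in $Z$, and $Z$ now has three holes. In both cases, Lemmas 9 and 10 exchange $A$ and $B$ at cost $O(1)$. ∎

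A *lane* is a corridor with $r\ge2$ slots. We write $L$ for its number of vertices and number its slots from left to right. Its *left reach* $m^L$ is $r$ if the lane is cyclic. Otherwise, $m^L$ is the minimum of $r$ and the capacity of the left side. The *right reach* $m^R$ is defined symmetrically, and is 0 if there is no right end. By (N2), the reach at an existing end is positive.

For $j\le m^L$, let $D^L(j)$ be the total distance, along the lane, from the first $j$ slots to the left end. For $j>m^L$, set $D^L(j)=\infty$. Define $D^R$ symmetrically. The lane is *passable* if $m^L+m^R>r$. By (N1):

$$\text{if } m^L<r,\text{ the left side has at most } m^L+1\text{ non-slots and at most } m^L+2\text{ slots.}\tag{1}$$

**Lemma 12.**

*(a) Any permutation of the first $j\le m^L$ slots of a lane can be realized at cost $O(D^L(j)\log n)$, and symmetrically on the right.*

*(b) Split a passable lane into its first $j$ and last $r-j$ slots, where $D=D^L(j)+D^R(r-j)$ is finite. Any permutation of its slots that sends $t$ robots from the first part to the second can be realized at cost $O((D+tL)\log n)$.*

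*Proof.* (a) Advance the $j$ robots to $p_1,\dots,p_j$. Since $r\le L/2+1$, they fill the lane only if $L=2$. The capacity behind them is at least $j$; for a cyclic lane, this holds because $G$ has at least $k$ holes. Apply Lemma 10 with $\delta=O(j)$, as given by Lemma 9, and note that $D^L(j)\ge j^2/2$.

(b) By (a), it suffices to exchange, as sets, the last $t$ robots of the first part with the first $t$ robots of the second. If $j+t\le m^L$, then (a) does this, since $D^L(j+t)\le D+tL$. The case $r-j+t\le m^R$ is symmetric.

Otherwise, the lane is separating, and both sides have $O(r)$ vertices by (1). Vacate a connected set of $j$ vertices of the left side that contains the end. Push the first part into it as onto a stack, filling it from the far end. Do the same on the right. This takes $O(r^2)=O(D)$ slides.

Popping $u$ robots from a stack back into the lane takes $O(ur)$ slides, and leaves that side with capacity at least $u$. By Lemma 10, the top $u$ robots of either stack can therefore be permuted at cost $O(ur+u^2\log u)$.

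As the lane is passable, we may assume by symmetry that $j<m^L$. Pop the top robot of the left stack to $p_1$, and bring the top robot of the right stack to $p_2$. The left side now has capacity at least 2. So the two top robots can be exchanged at cost $O(L)$.

To exchange the top $u$ robots of the stacks as sets, recursively exchange the top $\lceil u/2\rceil$. Then bring the other $\lfloor u/2\rfloor$ to the top of each stack, and exchange these recursively. For $u=t$, the total cost is $O(tL\log n)$. Finally, undo the pushes. ∎

The next lemma shows that no schedule can exceed the reach. For a lane $K$, let $\bar K$ be $K$ itself if $K$ is cyclic, and $K$ together with its ends otherwise.

**Lemma 13.** *Consider a separating lane $K$ and any operation.*

*(a) If the robot from slot $j$ never leaves $\bar K$, then it ends on slot $j$.*

*(b) If it first leaves $\bar K$ on the left, then $j\le m^L$, and symmetrically on the right.*

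*(c) Suppose that $K$ is not passable. Call the slots of the left side and the first $m^L$ slots of $K$ left slots, and the others right slots. Then robots from left slots end on left slots and never leave $\bar K$ on the right. Robots from right slots never leave $\bar K$ on the left.*

*Proof.* Rank the robots from left to right, leaving unordered those beyond the left end and those beyond the right end. A robot keeps its rank while it is on $\bar K$, which gives (a).

Let the left side have $q$ slots and initial capacity $m$. Suppose that a robot moves between the left end and a vertex beyond it. If the move is a slide, then this robot and all robots of lower rank fit into the side without its end. If it is a rotation, then they fit into the side, and the end lies on a cycle. In both cases the rank is at most $q+m$. This gives (b).

Together with the symmetric bound, it also gives (c): no reordering can involve both a rank at most $q+m^L$ and a larger rank. ∎

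## 6 Choosing the Lanes to Open

A *plan* for a lane consists of nonnegative integers with $a+c+b=a'+c+b'=r$, such that $\pi$ sends slot $a+i$ to slot $a'+i$ for all $1\le i\le c$. If $c=0$, we require $a=a'$. These $c$ robots form the *block* of the plan. The *price* of the plan is

$$D^L(a)+D^L(a')+D^R(b)+D^R(b')$$

plus the total distance, along the lane, from the block robots to their destinations. We fix a cheapest plan for every lane $K$. We also define

$$F_K=\min_j\big(D^L(j)+D^R(r-j)\big).$$

Every robot outside the blocks receives two *anchors*. Its start anchor is the left end of a lane if it starts on one of the first $a$ slots, and the right end if it starts on one of the last $b$. Its destination anchor is defined in the same way from $a'$ and $b'$. A slot outside the lanes is its own anchor.

We construct an instance of Fixed-Charge Design from $G$. Replace each passable lane $K$ by an edge of length $L+1$ and charge $F_K$, and delete the other lanes. All other edges have length 1 and charge 0. There is one pair for each robot outside the blocks, consisting of its two anchors.

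**Lemma 14.** *The total price of the plans and the optimum of the design instance are both $O(\|\pi\|)$.*

*Proof.* Fix an optimal operation for $\pi$. Let $\ell_K$ count its moves along edges that meet the lane $K$, so that $\sum_K\ell_K\le\|\pi\|$. A robot *stays* in $K$ if it starts in $K$ and never leaves $\bar K$.

Suppose that some robots stay. They are consecutive both at the start and at the end, so they form the block of a plan. For separating lanes, this uses Lemma 13(a). The robots that start before this block walk to the left end, and those that finish before it walk there from the left end. The same holds on the right. By Lemma 13(b), the price is finite, and hence it is $O(\ell_K)$.

If no robot stays, then those that first leave on the left form a prefix, and the others form a suffix. So $F_K\le\ell_K$, and there is a plan of price $2F_K$. In both cases, our cheapest plan has price $O(\ell_K)$.

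We now turn the walks of the robots outside our blocks into walks between their anchors. There are three kinds of lanes.

*Case 1: $K$ is not passable.* Apply Lemma 13(c). For robots from left slots, map every visit to $\bar K$ to the left end. For the other robots, map it to the right end. This agrees with the anchors, since $a,a'\le m^L$ and $b,b'\le m^R$.

*Case 2: $K$ is passable and some robot of our block stays.* Nobody passes this robot. Map each visit to $K$ to the end on the visitor's side of it. This again agrees with the anchors.

*Case 3: $K$ is passable and no robot of our block stays.* We claim that $F_K=O(\ell_K)$. We have shown this if no robot stays, and it follows from the price of our plan if our block is empty. Otherwise, our block and the staying block are nonempty and disjoint. Split the lane between them. The prefix is paid for by the plan whose block lies on the right, and the suffix by the other plan, which proves the claim. We buy $K$, and extend the walks that start or finish in $K$ to their anchors. The price of our plan pays for the extensions.

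After shortening the walks to paths, we have a design solution of cost $O(\|\pi\|)$. ∎

Compute an $\alpha$-approximate design solution, and call the lanes that it buys *open* and the others *closed*. Let $\Lambda=O(\alpha\|\pi\|)$ be its cost plus the total price of the plans. Let $H$ be $G$ without the closed lanes.

We give each lane a left and a right *depot*, which may be empty. For a closed lane, these are its first $a'$ and its last $b'$ slots. For an open lane, they are the two parts of a split that attains $F_K$. The *base* of a slot in a depot is the corresponding end of the lane. A slot outside the lanes is its own base.

For a depot $X$, let $D(X)$ be the total distance from its slots to their base, along the lane. Then $\sum_XD(X)\le\Lambda$.

**Lemma 15.** *We can find an operation of cost at most $\Lambda$ that takes the block robots of all closed lanes to their destinations. Afterwards, the distances in $H$ between the bases of the current slots and the bases of the destinations of the other robots sum to $O(\Lambda)$.*

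*Proof.* Assign to each block robot its walk along its lane. Assign to every other robot the walk through its start anchor, its design path and its destination anchor. These walks have total length at most $\Lambda$.

Since $\pi$ is a permutation, their net flow is a circulation. Its value along a closed lane is $a'-a$. Decompose it into directed cycles that agree with its direction on every edge. For each cycle that contains a slot, advance every robot on the cycle to the next slot on it. This costs the length of the cycle. The contents of each closed lane shift by $a'-a$ slots, so its block arrives at its destinations without leaving the lane.

For any other robot, reverse its motion in this operation, and append its assigned walk. The resulting walks have total length at most $2\Lambda$. They never pass through a closed lane: a nonempty block cannot be passed, and a closed lane with an empty block carries no flow.

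Deleting their parts in closed lanes therefore leaves walks in $H$, which start and finish at the bases of any closed-lane slots involved. Extending them to the bases of open-lane slots adds at most $2\sum_{K\text{ open}}F_K\le2\Lambda$. ∎

## 7 Routing in Batches

**Lemma 16.** *The permutation remaining after Lemma 15 can be realized at cost $O(\Lambda\log^4n\log\log n)$.*

*Proof.* We first construct a forest, then describe the routing as a list of instructions, and finally implement the instructions.

**The forest.** Join the two bases of each robot by a shortest path in $H$. Apply Theorem 7 to each component of the union of these paths, taken with multiplicities. We obtain a forest in which the robots' paths have total length $\Lambda'=O(\Lambda\log n\log\log n)$. Keep only the edges on these paths, and keep all bases as vertices.

Bases lie outside the lanes, so each lane belongs to the forest entirely or not at all. For a lane $K$ in the forest, let $\lambda_K\ge1$ be the number of paths through it, and set

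$$\beta_K=\min(\lambda_K,\lfloor r/2\rfloor,m^L,m^R)\ge1 .$$

Suppose that $m^L<r$. By (1), at most $2m^L+2$ slots have their base in the left side, so $\lambda_K\le8m^L$. The same holds on the right. Hence $\beta_K\ge\min(\lambda_K/8,\lfloor r/2\rfloor)$.

Move at most $\beta_K$ slots from one depot of $K$ to the other, so that both have at least $\beta_K$ slots. Both remain within reach. At most $3\lambda_K$ paths now use $K$, and the paths are unchanged elsewhere. The sum $D_K$ of the values $D(X)$ of the two depots is at most $F_K+\beta_KL$, and also at most $rL$. Using the first bound if $\beta_K\ge\lambda_K/8$, and the second otherwise, we get

$$(1+\lambda_K/\beta_K)(D_K+\beta_KL)=O(F_K+\lambda_KL).\tag{2}$$

Replace each lane of the forest by a path with two inner nodes, one for each depot. We call the edge between them a *ferry*. Attach every other nonempty depot to its base as a leaf. Edges joining a depot to its base have length 0. Every remaining slot with a base sits on its own vertex.

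Split vertices using edges of length 0, so that all degrees are at most 3. The *regions* are the components that remain when the ferries are deleted. The *load* of an edge is the number of robots whose path from their current slot to their destination uses it.

We use two kinds of instructions. A *swap* exchanges two robots on different nodes of one region. A *run* of a ferry exchanges at most $\beta_K$ robots of one of its depots with equally many of the other.

**The routing.** Regard each ferry with its two depots as one node. In each tree, choose an edge $e$ that leaves at most three quarters of the nodes on either side. We will exchange the robots that must cross $e$ in one direction with those that must cross it in the other, restoring all other robots. Then we recurse on the two sides.

Whatever pairing is used, no load increases. Indeed, the new path of an exchanged robot is contained in its own old path beyond $e$ and its partner's old path up to $e$.

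After $O(\log n)$ levels, only permutations within single nodes remain. By Lemma 12, they cost $O((\Lambda+\Lambda')\log n)$ in total.

To perform the exchange at $e$, root both sides at $e$, and call the robots that must cross $e$ *fresh*. Every region other than the two root regions has a *top depot*, which is the lower end of its parent ferry.

We define a procedure $\mathrm{Fetch}(R)$ for a region $R$. It is *applicable* if there is a fresh robot in or below $R$ that is not in the top depot of $R$. It ensures that $R$ itself contains such a robot. If $R$ already does, nothing happens. Otherwise, it proceeds as follows.

1. Choose a child region $R'$ that has a fresh robot in or below it. Let $X$ be its top depot, and let $K$ be the corresponding lane.
2. While $X$ has fewer than $\beta_K$ fresh robots and $\mathrm{Fetch}(R')$ is applicable, call it. Then swap a fresh robot of $R'$ outside $X$ with a non-fresh robot of $X$.
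3. Run the ferry, moving up as many fresh robots of $X$ as possible, to a maximum of $\beta_K$.

The upper depot of this ferry has at least $\beta_K$ slots and contains no fresh robot before Step 3. So fresh robots only ever move toward $e$. Every run either carries $\beta_K$ fresh robots or leaves none below the ferry.

Equally many robots must cross $e$ in each direction. We repeatedly call Fetch on both root regions, pick one fresh robot in each, and declare both non-fresh. At that moment the two robots could be swapped, because $e$ is not a ferry. By the argument of Observation 5, inserting these swaps and then undoing all other instructions performs exactly the required exchange.

The subtrees of one recursion level are disjoint. Over one level, therefore:

* the forest distances of all swaps sum to $O(\Lambda')$;
* the ferry of $K$ runs $O(1+\lambda_K/\beta_K)$ times; and
* a depot $X$ takes part in $O(|X|+\lambda_K)$ swaps if it is an end of the ferry of $K$, and in $O(|X|)$ swaps if it has no ferry.

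**The implementation.** The *port* of a depot is its slot closest to its base. Consider a swap that involves only ports and slots outside the lanes. On the corresponding path in $G$, any two consecutive slots have a junction between them, endpoints included.

Applying Lemma 11 along this path and back realizes the swap. The cost is proportional to the forest distance plus the distances from the ports to their bases. For a depot $X$, the latter distance is at most $D(X)/|X|$.

It remains to bring the required robots to the ports. Suppose that a depot $X$ takes part in $q$ swaps and $f$ ferry runs. Cut its swaps into at most $1+f+q/|X|$ groups of consecutive swaps, each of size at most $|X|$ and not interrupted by a run.

For a group of $u$ swaps, use Lemma 12(a) to bring the contents of the at most $u$ slots concerned to the $u$ slots nearest the base. Treat the two halves of the group recursively in the same way, and then undo the permutation. At the bottom of this recursion, each swap uses the port.

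The total distance of the $j$ nearest slots to the base, divided by $j$, is nondecreasing in $j$. So each of the $O(\log n)$ layers of this recursion costs $O(D(X)\log n)$. The overhead for $X$ is therefore

$$O\big((1+f+q/|X|)\,D(X)\log^2n\big).$$

A ferry run costs $O((D_K+\beta_KL)\log n)$, by Lemma 12(b). A depot with a ferry has at least $\beta_K$ slots. By (2), the lane $K$ thus contributes $O((F_K+\lambda_KL)\log^2n)$ per level. A depot $X$ without a ferry contributes $O(D(X)\log^2n)$.

One level of the routing costs $O((\Lambda+\Lambda')\log^2n)$, and there are $O(\log n)$ levels. ∎

## 8 Putting it Together

*Proof of Theorem 1.* Move the robots onto the slots by Lemma 8. Realize $\pi$ by Lemmas 15 and 16. Then reverse the schedule of Lemma 8 that leads from the destinations to the slots. Every step takes polynomial time, and the total length is

$$O(\alpha\log^4n\log\log n)\cdot(\mathrm{OPT}+\mathrm{vac}).$$

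Theorem 6 gives $\alpha=O(\log^4n)$.

In a discretized simple polygon, every edge that lies on a cycle lies on a unit square. So cyclic lanes have at most three vertices and charge $O(1)$. In the design instance, route every pair along a shortest path. The separating lanes on these paths must be bought by every solution, and the other charges are proportional to the lengths. Hence we can take $\alpha=O(1)$. ∎

## 9 Lower Bounds

### 9.1 Instances with One Hole

In the problem $\mathrm{MMSA}_3$, we are given a monotone formula $\Phi$ with $N$ occurrences of variables. It is a conjunction of *clauses*, each of which is a disjunction of *terms*, and each term is a conjunction of distinct variables. The goal is to satisfy $\Phi$ with the least number $\mu$ of true variables. Dinur and Safra [9] proved that approximating $\mu$ within $2^{\log^{1-\varepsilon}N}$ is NP-hard for every $\varepsilon>0$.

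*Proof of Theorem 2.* We may assume that $N\ge3$. We may also assume that some variable occurs in every term, which will make our graph connected. Fix an order of the variables, and let $M=N^2$.

**Construction.** For each variable $x$, create a cycle called its *belt*. It consists of $N$ sections. Each section contains, in order, an *entry edge*, a *short path* of $M$ vertices, an *exit edge*, and a *long path* of $NM$ vertices. A belt has length $R=N(M+NM+4)$. Give each occurrence of $x$ its own section.

For each clause $i$, create a *source hub* and a *sink hub*. Each is a cycle of length $2N+2$ with $N+1$ disjoint designated edges. On one designated edge of each hub, attach a triangle. Call the new vertices $s_i$ and $t_i$, respectively.

A *ladder* is a $2\times(2R+1)$ grid. It joins two edges when they are identified with its first and last rungs. For each term $x_1<\dots<x_u$ of clause $i$, use ladders to join:

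* an unused designated edge of the source hub to the entry edge of this occurrence of $x_1$;
* the exit edge of each $x_j$ to the entry edge of $x_{j+1}$; and
* the exit edge of $x_u$ to an unused designated edge of the sink hub.

The graph is subcubic and has $n=O(NR)=O(N^5)$ vertices. Leave one belt vertex empty, and put robots on all other vertices. The robots $A_i$ on $s_i$ and $B_i$ on $t_i$ must be exchanged, and all others must end where they start.

We show that $\mathrm{OPT}=\Theta(\mu MR)$. The upper bound uses only slides, and the lower bound allows rotations, so the result holds in both models.

**Upper bound.** Let $X$ be a smallest satisfying set of variables, and choose a satisfied term in each clause. Call the robots $A_i,B_i$ *marked*. By Observation 5, it suffices to bring each $A_i$ together with the hole into the triangle of $B_i$, where three slides exchange them. The other robots may be displaced arbitrarily.

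Between the stages below, each marked robot rests on its own triangle or on an inner rung of a ladder, with at most one per ladder. The hole can then reach any other vertex in at most $n$ slides, without disturbing a marked robot.

If a triangle or a 4-cycle contains the hole and one marked robot, then $O(1)$ slides place them on any two of its vertices. So a marked robot can be carried along a ladder at cost $O(R)$. It can also be moved between an end rung and the adjacent rung at cost $O(1)$. Sending the hole once around a hub or a belt advances the robots on it by one position.

First, bring each $A_i$ around its source hub into the first ladder of its chosen term. Then process the variables $x\in X$ in increasing order. Carry every robot whose next variable is $x$ to the rung next to its entry edge. Send the hole backwards around the belt of $x$ for $M+O(1)$ laps. Load each waiting robot when the hole passes its entry edge, and unload it when it meets the hole on its exit edge. Finally, bring each $A_i$ through its last ladder and around its sink hub.

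The belts cost $O(\mu MR)$. Everything else costs $O(N(n+R+N^2))=O(MR)$.

**Lower bound.** The *zone* of $x$ consists of the edges of its belt and of the nearer halves of the attached ladders, excluding their middle rungs. Different zones are disjoint.

Every cycle through a short or long path of the belt has at least $R$ edges in the zone. Indeed, either it reaches the middle of an attached ladder, or it goes all the way around the belt.

Suppose that a robot passes through such a path, which has $m$ vertices. Consider the time from its last visit to the first vertex until it leaves at the far end. At the start, the path contains at least $m-1$ robots. So the net flow of robots over the last edge during this time is at least $m-1$.

There is only one hole. Hence the net flow on the whole graph decomposes into at most one path and some cycles, all agreeing with its direction on every edge. At least $m-2$ of these cycles pass through the path. The schedule therefore makes at least $(m-2)R$ moves in the zone.

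Now take any schedule, of length $\ell$. If some $A_i$ passes through a long path, then $\ell\ge N(M-2)R\ge\mu(M-2)R$. Otherwise, each $A_i$ must pass through all the short paths of some term of clause $i$. The variables whose zones contain at least $(M-2)R$ moves then satisfy $\Phi$, and again $\ell\ge\mu(M-2)R$.

An approximation for CMP thus approximates $\mu$ within the same ratio, up to a constant. Since $n=O(N^5)$, the theorem follows from [9]. ∎

### 9.2 Instances with Distinct Terminals

Andrews [2] proved that Fixed-Charge Design on graphs of size $N$ has no polynomial-time $O(\log^{1/2-\varepsilon}N)$-approximation unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$.

*Proof of Theorem 3.* Take a design instance with $q$ pairs. By guessing the optimum and rounding, we may assume that the lengths $l_e\ge1$ and the charges $c_e$ are polynomially bounded integers. This loses a constant factor.

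Let $r_e=\lfloor c_e/l_e\rfloor$ and $\Delta=10(q+\sum_er_e)$. Replace each edge $e$ by a path with $\Delta l_e$ edges. In its middle third, place $r_e$ *blockers* on alternate vertices. The destination of each blocker is the next vertex. Attach $\Delta$ leaves to every original vertex. For each pair, add a *traveler* that starts and ends on private leaves of the two vertices of the pair. All terminals are distinct.

Given a design solution of cost $C$, park the blockers of each bought edge on leaves at one of its ends. Send the travelers one at a time, and then bring all blockers to their destinations. The length of this schedule is $O(\Delta C)$.

Conversely, given a schedule of length $\ell$, buy each edge whose path is fully traversed by some traveler. Every blocker of such a path must leave it at some time, and so travels at least $\Delta l_e/3$. The traveler itself pays $\Delta l_e$. Since $c_e\le(r_e+1)l_e$, the resulting design solution has cost $O(\ell/\Delta)$.

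The reduction has polynomial size and preserves ratios up to a constant. ∎

## 10 Conclusion

With distinct terminals, the best polynomial-time ratio for CMP on general graphs is a power of $\log n$, under the assumption of Theorem 3. Without this condition, the problem is hard to approximate within $2^{\log^{1-\varepsilon}n}$. The difference comes from the way degree-2 paths are cleared. Nearby holes clear each path locally, whereas a crowded graph forces distant paths to move together.

We have not determined the exponent of the logarithm, which our bounds place between $1/2$ and $8+o(1)$. Our hardness constructions are also not planar. This leaves two questions.

1. Is there a constant-factor approximation on discretized simple polygons when the terminals are distinct?
2. Can the term vac be removed from Theorem 1 on subgrids, or on planar graphs?
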